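\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cZ{\mathcal Z}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wr}{Wr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Soliton resolution for KP-I]{Soliton resolution for the KP-I equation on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove soliton resolution for the Kadomtsev-Petviashvili-I (KP-I) equation with periodic transverse variable, for exponentially localized data of any size. Generic solutions converge uniformly to a sum of explicit chains of lumps.
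\end{abstract}
\subjclass{35Q53, 35B40, 37K15}
\keywords{dispersive equations, solitary waves, long time behavior.}
\maketitle

\section{Introduction}

A global solution of a nonlinear dispersive equation is expected to separate into solitary waves and a remainder which disperses. This is the soliton resolution conjecture. For integrable equations in one dimension it can be approached by inverse scattering and steepest descent \cite{DZ}, and for the Benjamin-Ono equation it has recently been deduced from an explicit formula \cite{GGM}. Much less is known about large solutions in two dimensions.

We consider the KP-I equation
\begin{equation}\label{kp}
u_t+u_{xxx}-3\partial_x^{-1}u_{yy}+6uu_x=0,\qquad (x,y)\in\R\times\T,
\end{equation}
where $u$ is real, $\T=\R/2\pi\Z$ and $\partial_x^{-1}$ is the multiplier $(i\xi)^{-1}$. Other periods and normalizations reduce to this one by scaling. Let $Z$ be the space of real functions with finite norm
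$$
\|u\|_Z=\|u\|_{L^2}+\|u_{xx}\|_{L^2}+\|\partial_x^{-2}u_{yy}\|_{L^2}.
$$
Ionescu and Kenig \cite{IK} proved that \eqref{kp} is globally well-posed in $Z$. Their solutions belong to $C(\R;Z)$, and the conservation of the $L^2$ norm, the energy and the third invariant gives
\begin{equation}\label{ik}
\sup_t\|u(t)\|_Z<\infty .
\end{equation}
The flow extends to the energy space, on the plane \cite{IKT} and on the cylinder \cite{Ro}. On the plane it is not uniformly continuous on bounded sets of that space, as Koch and Tzvetkov showed \cite{KT}.

On the plane, long time asymptotics are known for small data \cite{HIT,DLP}, and virial identities give decay of large solutions in certain regions \cite{MMPP}. On the cylinder, the KdV line soliton is orbitally stable below a critical speed and unstable above it \cite{RT1,RT2}. There are also explicit solutions in which it emits a chain of lumps \cite{PS,LGZZ}. We know of no earlier result identifying the asymptotic state of a general solution on the cylinder. One obstacle is that the velocity $3(n^2\xi^{-2}-\xi^2)$ of the linear wave $e^{i(\xi x+ny)}$ takes every real value for each $n\ne0$. The waves of speed zero are those exploited in \cite{KT}. Thus no region of space-time is free of radiation.

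We first describe the solitary waves. Let $\C_+$ be the upper half-plane and
$$
e_k=\exp i(kx-k^2y+4k^3t).
$$
A function $\phi\in Z$ is a \emph{multi-soliton with spectrum in} a finite set $\Lambda\subset\C_+$ if
\begin{equation}\label{multi}
\phi=2\partial_x^2\log\Wr(f_1,\dots,f_d),
\end{equation}
where the Wronskian, taken in $x$, has no zeros, and each $f_i$ is a finite linear combination of the functions $\partial_k^me_k|_{t=0}$, $k\in\Lambda\cup\overline\Lambda$. If $\Lambda$ is empty, this means $\phi=0$. This is the classical soliton formula for the KP equation. It contains the line solitons, the waves $Q_{\lambda,\gamma}$ below, and their nonlinear superpositions.

Let $\sigma k=\sqrt{k^2-1}\in\C_+$. The map $\sigma$ is a bijection from $\C_+$ onto $\C_+\setminus i(0,1]$. For $\lambda=\sigma k$, $s=\lambda-k$ and $\gamma\in\C\setminus\{0\}$, set
\begin{equation}\label{zaitsev}
Q_{\lambda,\gamma}=2\partial_x^2\log\Big(|1+\zeta|^2+\frac{|s\zeta|^2}{4\im k\im\lambda}\Big),\qquad
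\zeta=\gamma\frac{e_\lambda}{e_k}=\gamma e^{i(sx+y+(s^3+3/s)t)} .
\end{equation}
This is a Zaitsev wave \cite{Za,LGZZ}: a travelling chain with one lump per period, exponentially localized in $x$. Its velocity in the $x$ direction is $c(\lambda)=-\im(s^3+3/s)/\im s>0$.

Fix any $\varepsilon>0$ and let $Y$ be the Banach space of $u\in Z$ with $e^{\varepsilon|x|}u\in L^2$. The \emph{discrete spectrum} $\cZ$ of $u_0\in Y$ is the set of $k\in\C_+$ for which
$$
(i\partial_y+\partial_x^2+2ik\partial_x+u_0)\nu=0
$$
has a bounded solution $\nu\neq0$ on $\R\times\T$ which tends to $0$ as $x\to-\infty$. It is the zero set of a holomorphic function $\Delta$ defined in Section~3, and its bounded subsets are finite. Our first theorem has no smallness or spectral hypothesis.

\begin{theorem}\label{th1}
Let $u$ be the solution of \eqref{kp} with data $u_0\in Y$. There are finite sets $\Sigma_c\subset\cZ\cup\sigma^{-1}\cZ$, $c\in\R$, with the following property. Every sequence $t_j\to+\infty$ has a subsequence along which
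$$
\lim_{N\to\infty}\limsup_{j\to\infty}\Big\|u(t_j,x,y)-\sum_{i\le N}\phi^i(x-x^i_j,y)\Big\|_{L^\infty(\R\times\T)}=0 .
$$
Here the family $(\phi^i)$ is finite or countable, $|x_j^i-x_j^{i'}|\to\infty$ for $i\ne i'$, $x^i_j/t_j\to c_i\in\R$, and $\phi^i$ is a multi-soliton with spectrum in $\Sigma_{c_i}$.

If $\cZ\cap i(0,1]=\emptyset$, the numbers $c$ with $\Sigma_c\ne\emptyset$ are positive and have no finite accumulation point. If $\cZ=\emptyset$, then $\|u(t)\|_{L^\infty}\to0$ as $t\to+\infty$.
\end{theorem}

We call $u_0$ \emph{regular} if the zeros of $\Delta$ are simple, $\cZ$ meets neither $i(0,1]$ nor $\sigma\cZ$, and the velocities $c(\lambda)$, $\lambda\in\cZ$, are distinct. For such data no subsequence and no modulation is needed.

\begin{theorem}\label{th2}
The regular data form a dense $G_\delta$ subset of $Y$. If $u_0$ is regular, there are constants $\gamma_\lambda\ne0$, $\lambda\in\cZ$, such that
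$$
\lim_{R\to\infty}\limsup_{t\to+\infty}\Big\|u(t)-\sum_{\lambda\in\cZ,\ c(\lambda)\le R}Q_{\lambda,\gamma_\lambda}(t)\Big\|_{L^\infty(\R\times\T)}=0,
$$
each of the sums being finite.
\end{theorem}

Several ingredients of the proof come from earlier work. Our Jost solutions are periodic versions of those used on the plane in \cite{Ma,FA,Zh}, and their triangular structure is that of Beals and Coifman \cite{BC}. The scalar factor $\delta$ of Section~6 plays the role of the factor of Deift and Zhou \cite{DZ}. The principle that limits of translates are reflectionless is familiar, for spatial shifts of Jacobi matrices, from Remling's theorem \cite{Re}. Weak limits along rays are also used in \cite{GGM}. The passage from a rational Baker-Akhiezer function to a Wronskian is classical, see \cite{SW}. The new points are a bound in the Hardy space which is uniform in time, and the way it removes the radiation of infinitely many transverse modes. We never solve the inverse scattering problem.

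\section{Outline of the proof of Theorem~\ref{th1}}

We have to identify the local limits $\phi$ of $u(t_j,x+x_j,y)$ when $x_j/t_j\to c$. There are four steps.
\begin{enumerate}
\item We construct Jost solutions $e_k\mu(k)$ and $e_k^{-1}\mu^*(k)$ of the Lax pair and of its transpose. After multiplication by Blaschke products independent of $t$, the functions $\mu$ and $\mu^*$ belong to the Smirnov class of $\C_+$.
\item The Lax operator is self-adjoint. The spectral theorem bounds $\mu$ and $\mu^*$ in a weighted $L^2$ space on the real axis, uniformly in $t$. By the first step this is a bound in the Hardy space $H^2$.
\item We pass to the limit. The jump across the real axis becomes multiplication by a positive function, and all but finitely many poles can be removed by a scalar factor.
\item The limit is therefore rational in $k$, up to a scalar factor. This forces \eqref{multi}.
\end{enumerate}

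The mechanism of the third step is the following. On the real axis, $k$ is coupled to all $l$ with $l^2-k^2\in\Z$. The coupling carries the phase $t(\theta(l)-\theta(k))$, where
\begin{equation}\label{phase}
\theta(k)=ck+4k^3,\qquad \frac{d}{dl}\big(\theta(l)-\theta(k)\big)=\frac{(l-k)(12kl-c)}{k}=:\vartheta(k,l),
\end{equation}
the derivative being taken with $l^2-k^2$ fixed. A bounded sequence in $H^2$, multiplied by a fast oscillation of positive frequency, tends weakly to zero. For negative frequency the same is true of its conjugate. So for each $l\ne k$ we discard either $\mu(l)$ or $\overline{\mu^*(l)}$, according to the sign of $\vartheta$. Only one direction in the space of solutions survives, and hence $\mu(k)$ and $\overline{\mu^*(k)}$ become proportional.

\section{Construction of the Jost solutions}

Integrals over $\R\times\T$ are taken with respect to $dx\,dy/2\pi$, and transposes refer to the pairing $\int fg$. We write $[f]$ for the mean in $y$, $L^pL^q$ for $L^p_xL^q_y$, and $\cB=L^\infty L^4$. Let $\cH^s$ be the Sobolev space with weight $(1+|\xi|+|n|^{1/2})^s$. Then $Z\subset\cH^2\subset L^2L^\infty$, and
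\begin{equation}\label{sob}
\|f\|_{L^\infty}\le C\|f\|_{L^2}^{1/4}\|f\|_{\cH^2}^{3/4}.
\end{equation}
Functions in $\cH^2$ vanish at infinity, and bounded sets of $\cH^2$ are precompact for locally uniform convergence. For $s\ge2$, elements of $\cH^s$ are multipliers of $\cH^r$, $0\le r\le s$.

We refer to \cite{Si} for the Schatten classes $S_p$ and the determinant $\det_3$, and to \cite{Ga} for Hardy spaces. A holomorphic function $f$ on $\C_+$ is in the Smirnov class $N^+$ if $\log|f|$ is majorized by a Poisson integral. We recall that $N^+\cap L^2(\R)=H^2$. We set $\N=\{1,2,\dots\}$. Throughout, $u$ is the solution with data $u_0\in Y$.

\subsection{Decay in space and the Lax pair}
Write \eqref{kp} as $u_t=\partial_xJ$, with
$$
J=-u_{xx}-3u^2+3\partial_x^{-2}u_{yy}\in C(\R;L^2),
$$
and let $w=\partial_x^{-1}u_y$. The flow does not preserve exponential decay, but it preserves enough.

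\begin{lemma}\label{weight}
We have $\|xu(t)\|_{L^2}\le C(1+|t|)$. Moreover
\begin{equation}\label{far}
|u(t,x,y)|\le CR^{-1/4}\quad\text{for } |x|\ge Rt,\quad R,t\ge1,
\end{equation}
and $u(t)$ is continuous in $t$ for the norm $\|u\|_*=\|\langle x\rangle^{1/8}u\|_{L^1L^4}$.
\end{lemma}

\begin{proof}
Let $\rho=\langle x\rangle/\langle\eta x\rangle$, $0<\eta<1$, and $f=\rho\rho'$. Then $|f|\le C\rho$ and $|f'|\le C$ uniformly in $\eta$. Integration by parts gives
$$
\frac12\frac d{dt}\int\rho^2u^2=\int f\,(2uu_{xx}-u_x^2+4u^3+3w^2).
$$
We have $\int fu_x^2=-\int(fuu_{xx}+f'uu_x)$ and
$$
\int fw^2=\int\big(fu+f'\partial_x^{-1}(u-[u])\big)\partial_x^{-2}u_{yy}.
$$
By \eqref{ik} the derivative is thus bounded by $C(1+\|\rho u\|_{L^2})$. We integrate and let $\eta\to0$. Estimate \eqref{far} follows from \eqref{sob} applied to a cut-off of $u$. Continuity follows from $\|f\|_*\le C\|\langle x\rangle f\|_{L^2}^{3/4}\|f\|_{\cH^2}^{1/4}$.
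\end{proof}

Equation \eqref{kp} reads $u_t=BL-LB$, where
$$
L=i\partial_y+\partial_x^2+u,\qquad B=-4\partial_x^3-6u\partial_x-3u_x+3iw .
$$
Set $L_k=e_k^{-1}Le_k$. The operator $u-L_k$ has symbol $n+\xi^2+2k\xi$. For $k\in\C_+$ this symbol vanishes only at the origin, so the null functions of $u-L_k$ in $L^2+\cB$ are the constants.

\begin{lemma}\label{reg}
Let $k\in\C_+$ and let the potential belong to $\cH^s$, with $s\ge2$ an integer. Suppose that $L_k\mu=0$ or $L_k^T\mu=0$, and that the $L^2$ norms of $\mu$ on the strips $[m,m+1]\times\T$ are at most $1$. Then
$$
\|\mu\|_{L^\infty}+\|\mu_x\|_{\cH^s}+\|\mu-[\mu]\|_{\cH^{s+1}}\le C,
$$
locally uniformly in $k$ and uniformly on bounded sets of potentials.
\end{lemma}

\begin{proof}
By \eqref{sob} on each strip, $u\mu\in L^2$. The modulus of the symbol is at least $c(1+|\xi|+|n|^{1/2})$ for $n\neq0$, and at least $c|\xi|(1+|\xi|)$ for $n=0$. So $u\mu\in\cH^r$ implies that $\mu-[\mu]$ and $[\mu]_x$ are in $\cH^{r+1}$ and that $[\mu]$ is bounded. If $r<s$, this gives $u\mu\in\cH^{r+1}$, and we iterate.
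\end{proof}

\subsection{The integral equations}
For $k\in\C_+$ let $k_n^2=k^2-n$, $\im k_n\ge0$. Thus $k_n=\sigma^nk$ for $n\ge0$, and $\im k_n-\im k$ has the sign of $n$. Let $G=G(k)$ act on the mode $e^{iny}$ by convolution with
$$
g_n(x)=\frac{i}{2k_n}e^{ik_n|x|-ikx}\quad(n\ge1),\qquad
g_n(x)=\frac{\sin k_nx}{k_n}e^{-ikx}1_{x<0}\quad(n\le0),
$$
and set $\tilde Gf=Gf+\frac i{2k}\int f$. Both operators are right inverses of $u-L_k$. For integrable $f$, $[Gf]\to0$ at $+\infty$ and $[\tilde Gf]\to0$ at $-\infty$. We have
\begin{equation}\label{gn}
\|g_n\|_{L^\infty}\le C/(|k_n|+\im k).
\end{equation}
Indeed $|g_n|\le1/|k_n|$ always, and $|g_n|\le|x|e^{-|x|\im k/2}$ if $|k_n|\le\im k/2$. In the variable $y$ we have $L^{8/5}\subset H^{-1/8}$ and $H^{1/4}\subset L^4$. Hence $G$ maps $L^1L^{8/5}$ to $\cB$, with norm at most $C(1+\dist(k^2,\N\cup\{0\})^{-1/2})$. This norm tends to $0$ as $\im k\to\infty$.

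Write $u=vv'$ with $v=|v'|=|u|^{1/2}$, and set
$$
A=vGv'=\sum_nA_n,\qquad \tilde A=v\tilde Gv',
$$
where $A_n$ is the contribution of $g_n$. The operator $1-Gu$ is invertible on $\cB$ exactly when $1-A$ is invertible on $L^2$, and then $(1-Gu)^{-1}=1+Gv'(1-A)^{-1}v$. For $I\subset\Z$,
\begin{equation}\label{s3}
\Big\|\sum_{n\in I}A_n\Big\|_{S_3}\le C\|v\|_{L^2L^6}\|v'\|_{L^2L^6}\Big(\sum_{n\in I}\|g_n\|_{L^\infty}^3\Big)^{1/3}.
\end{equation}
This follows by trilinear interpolation between the corresponding bounds with $(S_2,L^2L^4,\ell^2)$, which is Young's inequality in $y$, and with $(S_\infty,L^2L^\infty,\ell^\infty)$, which is immediate. Hence $A$ and $\tilde A$ are holomorphic with values in $S_3$ and tend to $0$ as $\im k\to\infty$. By dominated convergence they are continuous up to the real points with $k^2\notin\Z$.

We define the meromorphic functions
$$
\mu=(1-Gu)^{-1}1,\qquad\mu^*=(1-\tilde G^Tu)^{-1}1,\qquad a=1-\frac i{2k}\int u\mu,
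$$
and set $\psi=e_k\mu$, $\psi^*=e_k^{-1}\mu^*$. Then $L\psi=L\overline{\psi^*}=0$, and $a\mu^*=(1-G^Tu)^{-1}1$. Both $\mu$ and $\mu^*$ tend to $1$ at $+\infty$, and $\mu\to a$ at $-\infty$.

If $l^2-k^2\in\Z$, the Wronskian $W(f,g)=[f_xg-fg_x]$ of $\psi(k)$ and $\psi^*(l)$ is independent of $x$. Letting $x$ tend to the appropriate infinity gives
\begin{equation}\label{wr}
W(\psi(k),\psi^*(k))=2ik,\qquad W(\psi(k),\psi^*(l))=0\quad(l\neq k).
\end{equation}

\begin{lemma}\label{time}
The functions $\psi$ and $\overline{\psi^*}$ satisfy $f_t=Bf$ in the sense of distributions. The function $a$ is independent of $t$.
\end{lemma}

\begin{proof}
By analytic continuation we may take $\im k$ so large that the Neumann series converges on a given bounded time interval. Let $J_h$ be the average of $J$ over $[t,t+h]$. Then
$$
\frac{\mu(t+h)-\mu(t)}h=(1-Gu(t+h))^{-1}\big(G\partial_x(\mu J_h)-G(\mu_xJ_h)\big).
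$$
The multiplier $G\partial_x$ is bounded on $L^2$, and $u,\mu_x\in L^2L^\infty$. Hence $\mu_t$ exists and lies in $L^2+G(L^1L^2)$.

Let $B_k=e_k^{-1}(B-4ik^3)e_k$. By Lemma~\ref{reg}, $B_k\mu\in L^2$. The Lax identity extends by density to $u\in Z$ and $\mu\in\cH^3_{loc}$, so $\nu=\mu_t-B_k\mu$ satisfies $L_k\nu=0$. Thus $\nu-Gu\nu$ is a constant in $L^2+G(L^1L^2)$, which must be zero. Hence $\nu=Gu\nu\in\cB$ and $\nu=0$. In particular $\mu(t)-\mu(0)\in L^2$, so $a$ is constant. The proof for $\mu^*$ is the same.
\end{proof}

\subsection{The Smirnov class}
Set
$$
\Delta={\det}_3(1-\tilde A),\qquad D={\det}_3(1-A)\exp\Big(-\frac12\sum_{n\ge1}\tr A_n^2\Big).
$$
At $t=0$ the zero set of $\Delta$ is $\cZ$. We have
$$
\tr A_n^2=\iint g_n(x-x')g_n(x'-x)[u](x)[u](x')\,dx\,dx'.
$$
This vanishes for $n\le0$ and is $O(|k_n|^{-2}(1+\im k_n)^{-1})$ for $n\ge1$, so the series converges.

\begin{lemma}\label{smirnov}
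The zeros of $\Delta$, with their multiplicities, are independent of $t$, and bounded subsets of $\cZ$ are finite. The Blaschke products $\beta^*$ and $\beta$ formed with the zeros of $\Delta$ and of $\Delta\circ\sigma$ converge. For every $t$ and every compactly supported $\chi\in L^2$, the functions $\beta\int\mu\chi$ and $\beta^*\int\mu^*\chi$ belong to $N^+$. On the real axis, $\log^+\|\mu\|_\cB$ and $\log^+\|\mu^*\|_\cB$ belong to $L^1(dk/(1+k^2))$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $t$. We use the identity
\begin{equation}\label{det}
{\det}_3(1-A'-K)={\det}_3(1-A')\det\big(1-(1-A')^{-1}K\big)e^{\tr(K+A'K+K^2/2)},
\end{equation}
valid for $A'\in S_3$ and $K\in S_1$.

\emph{Step 1: upper bounds.} By \eqref{s3} there is $N$, independent of $k$, such that $A'=\sum_{|k_n|>N}A_n$ has $S_3$ norm at most $1/2$. The sum $K=A-A'$ has a bounded number of terms. Each of them has the form
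$$
A_n=\frac1{4\pi k_n}\int_\R\Big(\frac1{\xi+k-k_n}-\frac1{\xi+k+k_n}\Big)T(\xi)\,d\xi,
$$
with $T(\xi)=ve^{i(\xi x+ny)}\otimes v'e^{-i(\xi x+ny)}$, and with $1/(\xi+i0)$ as first fraction if $n=0$. Since $\|u\|_*<\infty$, $T$ is bounded and H\"older continuous of exponent $1/16$ in $S_1$, uniformly in $n$. By Privalov's theorem its Cauchy integral, defined up to a constant, is uniformly H\"older continuous in each closed half-plane and has a bounded jump. For $n\le0$ both points $-k\pm k_n$ lie on the lower side. Hence
$$
\|A_n\|_{S_1}\le C|k_n|^{-15/16}\quad(n\le0),\qquad\|A_n\|_{S_1}\le C|k_n|^{-1}\quad(n\ge1).
$$
Set
$$
b(k)=1+|k|^{1/2}+|k|^{-15/16}+\dist(k^2,\N)^{-1/2}.
$$
At most one $n$ has $|k_n|^2<1/2$. So outside the sets $|k^2+m|<1/4$, $m\in\N$,
$$
\|K\|_{S_1}+\Big|\tr K^2-\sum_{n\ge1}\tr A_n^2\Big|\le Cb(k).
$$
Now \eqref{det} and the inequality $\|\det(1-X)(1-X)^{-1}\|\le\exp\|X\|_{S_1}$ give
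\begin{equation}\label{upper}
|D|+|aD|+\|D\mu\|_\cB+\|aD\mu^*\|_\cB\le e^{Cb(k)} .
\end{equation}
By the maximum principle this also holds in the excluded sets. We have $b\in L^1(dk/(1+k^2))$, and $b(k)$ is at most a constant times the average of $b$ over $[\re k-\im k,\re k+\im k]$. So $b$ is majorized by a Poisson integral. Thus $D$, $aD$, $D\int\mu\chi$ and $aD\int\mu^*\chi$ are in $N^+$.

\emph{Step 2: a functional equation.} The kernels of $e_kG(k)e_k^{-1}$ and $e_{\sigma k}\tilde G(\sigma k)e_{\sigma k}^{-1}$ coincide. Therefore $\tr A(k)^j=\tr\tilde A(\sigma k)^j$ for $j\ge3$: after truncation to finitely many modes both are the same absolutely convergent integral. Hence $\det_3(1-A(k))=\Delta(\sigma k)$.

Apply \eqref{det} with $A'=A$ and the rank one operator $K=\tilde A-A$. The middle factor is $a$. So $aD$ has the zeros of $\Delta$, $D$ has those of $\Delta\circ\sigma$, and
$$
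D(k)=\Big(aD\exp\tr\big((1+A-A_0)K\big)\Big)(\sigma k).
$$
We iterate this $m$ times. For $k$ in a bounded set and $m$ large, $D(k_m)$ is close to $1$. At the point $k_j$, $j\geq1$, we have $\|K\|_{S_1}\le C/|k_j|$, and $\|A-A_0\|\le C(1+\max_{n>j}|k_n|^{-1})$ by \eqref{gn} and \eqref{s3}. These two bounds are never large together. Thus, on bounded sets,
\begin{equation}\label{prod}
\log|D(k)|=\sum_{j=1}^m\log|a(k_j)|+O\big(1+\dist(k^2,\N)^{-1/2}\big).
\end{equation}
By Lemma~\ref{time}, the zeros of $D$ and $aD$ are independent of $t$.

\emph{Step 3: there is no singular factor.} We compute $a$ at $t=0$. By interpolation, $e^{\eta|x|}u_0\in L^1L^4$ for some $\eta>0$. Near a real point $\kappa$, each $g_n$ continues holomorphically in $(k-\kappa)^{1/2}$, with arbitrarily small exponential growth in $x$, except that one $g_n$ may have a simple pole with a residue of rank one. By \eqref{s3} and the meromorphic Fredholm theorem, $a$ is meromorphic in $(k-\kappa)^{1/2}$. Since $a(i\infty)=1$, $|a|$ is comparable to a power of $|k-\kappa|$ near $\kappa$.

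It now follows from \eqref{prod} that, for every $t$, $\log|D|$ and $\log|aD|$ are at least $-C|k-\kappa|^{-1/2}$ near each real $\kappa$. So the zeros do not accumulate at $\kappa$, and the singular measures of $D$ and $aD$ vanish near $\kappa$. Both functions tend to $1$ at $i\infty$, which excludes a factor $e^{i\tau k}$. Hence $D/\beta$ and $aD/\beta^*$ are outer, and the lemma follows from \eqref{upper}.
\end{proof}

By \eqref{prod} there is a discrete subset of $\R$, independent of $t$, outside which $\mu$ and $\mu^*$ have boundary values in $\cB$ for all $t$. These solve the same integral equations and satisfy Lemma~\ref{time}.

\subsection{Strings}
The poles of $\mu$ and $\mu^*$ lie in $\Sigma=\cZ\cup\sigma^{-1}\cZ$. We divide $\Sigma$ into \emph{strings}. Take a maximal sequence $\lambda_1,\dots,\lambda_n$ in $\cZ$ with $\lambda_{i+1}=\sigma\lambda_i$. If $\lambda_1\in i(0,1]$, we call it an \emph{open} string. Otherwise we add $\lambda_0=\sigma^{-1}\lambda_1$ and call $\lambda_0,\dots,\lambda_n$ a \emph{closed} string.

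\begin{lemma}\label{strings}
These maximal sequences are finite, and there are finitely many open strings. For a closed string, the kernel
\begin{equation}\label{kernel}
\sum_{i=0}^n\frac1{k_i}\,\psi(k_i)\otimes\psi^*(k_i)
\end{equation}
is holomorphic at $k=\lambda_0$.
\end{lemma}

\begin{proof}
Since $\im k$ is bounded on $\cZ$, the sequences end on the right and $\cZ$ has finitely many imaginary points. Let $z\notin\R$ and $k^2=z+m$, with $m\to+\infty$ in $\N$. Then $\im k\to0$. After conjugation by $e^{i(x\re k-my)}$, the kernels of $\tilde G(k)$ converge pointwise in each mode to those of $(H_0-z)^{-1}$, where $H_0=-i\partial_y-\partial_x^2$. By \eqref{gn} and \eqref{s3}, the conjugated operators $1-\tilde A(k)$ converge in norm to $1-v(H_0-z)^{-1}v'$. This operator is invertible because $H=H_0-u=-L$ is self-adjoint. So $k\notin\cZ$ for large $m$, and the sequences end on the left.

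Let $\tilde\Gamma=(1-\tilde Gu)^{-1}\tilde G$ and $\cG(k)=e_k\tilde\Gamma e_k^{-1}$, acting on test functions. It is holomorphic outside $\cZ$. Comparing Neumann series for large $\im k$ shows that $e_k(1-Gu)^{-1}Ge_k^{-1}=\cG(\sigma k)$. The resolvent identity then gives
\begin{equation}\label{jump}
\cG(k)-\cG(\sigma k)=\frac i{2k}\,\psi(k)\otimes\psi^*(k).
\end{equation}
So \eqref{kernel} telescopes, and neither $\lambda_0$ nor $\sigma\lambda_n$ is in $\cZ$.
\end{proof}

\section{Bounds for the Jost solutions}

We recall the formulas of stationary scattering theory for $H$; compare \cite{Ya}. For $0<E<1$ let
$$
\Lambda_E=\{l\in\R: l^2-E\in\Z\},\qquad\epsilon_l=e^{iEy}e_l .
$$
The $\epsilon_l$ are periodic and $H_0\epsilon_l=E\epsilon_l$. Let $\mathfrak h_E$ be the space of sequences on $\Lambda_E$ with scalar product $(p,q)=\sum|l|\,p(l)\overline{q(l)}$. Define $\cE:\mathfrak h_E\to\cB$ and its adjoint $\cE^*:L^1L^2\to\mathfrak h_E$ by
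$$
\cE p=\sum_lp(l)\epsilon_l,\qquad(\cE^*f)(l)=\frac1{|l|}\int f\overline{\epsilon_l}.
$$
The operator $\cE^*$ is compact, since $\|1_{|l|>R}\,\cE^*\|\le CR^{-1/2}$.

In the mode containing $\epsilon_{\pm l}$, $l>0$, the operators $R_0^\pm=(H_0-E\mp i0)^{-1}$ have kernels $\pm\frac i{2l}e^{\pm il|x|}$. Hence
$$
R_0^+-R_0^-=\tfrac i2\cE\cE^* .
$$
By \eqref{s3}, $\det_3(1-v(H_0-z)^{-1}v')$ is continuous up to $(0,1)$, and it has no non-real zeros. So for each $t$, the operators $1-R_0^\pm u$ are invertible on $\cB$ for almost every $E$. Set
$$
\Phi=(1-R_0^+u)^{-1}\cE,\qquad S=1+\tfrac i2\cE^*u\Phi .
$$
Then $S-1$ is compact. The resolvent identity shows that $S^*S=1$, and that the jump of $(H-z)^{-1}$ at $E$ is $\frac i2\Phi\Phi^*$. By the spectral theorem and Fatou's lemma,
\begin{equation}\label{stone}
\int_0^1\|\Phi^*f\|^2\,dE\le4\pi\|f\|_{L^2}^2
\end{equation}
for compactly supported $f$. The constant does not depend on the potential. This is the source of all our uniformity in time.

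\begin{lemma}\label{bases}
For almost every $E$ there are vectors $p_k,q_k\in\mathfrak h_E$, $k\in\Lambda_E$, independent of $t$, such that
$$
\epsilon_k\mu(k)=\Phi p_k,\qquad\epsilon_k\overline{\mu^*(k)}=\Phi q_k
$$
whenever $\Phi$ is defined. They satisfy $(p_k,q_k)=|k|$ and $(p_k,q_l)=0$ for $l\ne k$, and the $p_k$ span a dense subspace. The function $\omega(k)=1+\|p_k\|+\|q_k\|$ satisfies $\log\omega\in L^1(dk/(1+k^2))$.
\end{lemma}

\begin{proof}
Let $(\Pi,\tilde\Pi)=(1_{l\ge k},1_{l>k})$ if $k>0$, and $(\Pi,\tilde\Pi)=(1_{l>k},1_{l\ge k})$ if $k<0$. For $0<n<k^2$ the boundary value of $k_n$ has the sign of $k$. Comparing kernels, we find
$$
\epsilon_kG\epsilon_k^{-1}=R_0^+-\tfrac i2\cE\Pi\cE^*,\qquad
\epsilon_k\tilde G\epsilon_k^{-1}=R_0^+-\tfrac i2\cE\tilde\Pi\cE^* .
$$
The adjoint of the second operator is $R_0^+-\frac i2\cE(1-\tilde\Pi)\cE^*$. Let $1_k$ be the indicator of $\{k\}$. Then $\varphi=\epsilon_k\mu$ satisfies
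$$
\varphi=\cE p_k+R_0^+u\varphi,\qquad p_k:=1_k-\tfrac i2\Pi\cE^*u\varphi .
$$
We define $q_k$ in the same way from $\epsilon_k\overline{\mu^*}$ and $1-\tilde\Pi$.

For $l>0$, the number $p_k(\pm l)$ is the coefficient of $\epsilon_{\pm l}$ in the asymptotics, as $x\to\mp\infty$, of the corresponding mode of $\varphi$. Translate the equation $\varphi_t=B\varphi$ to $\mp\infty$ by multiples of $2\pi/l$. Since $u,u_x,w\in C(\R;L^2)$, the asymptotic wave is annihilated by $\partial_t+4\partial_x^3$. So are $\epsilon_{\pm l}$, and hence $p_k$ is independent of $t$. The same holds for $q_k$. Moreover
$$
\|p_k\|\le|k|^{1/2}+C\dist(k^2,\Z)^{-1/4}\|\mu(k)\|_\cB,
$$
and similarly for $q_k$. So Lemma~\ref{smirnov} gives the claim on $\omega$.

By the definition of $S$,
$$
(1-\Pi)p_k+\Pi Sp_k=1_k,\qquad\tilde\Pi q_k+(1-\tilde\Pi)Sq_k=1_k .
$$
Thus $p_k$ and $Sq_k$ are supported in $\{l\ge k\}$, while $Sp_k$ and $q_k$ are supported in $\{l\le k\}$. At the point $k$, both $Sp_k$ and $Sq_k$ equal $1$ if $k>0$, and both $p_k$ and $q_k$ equal $1$ if $k<0$. Since $S$ is isometric, this gives the biorthogonality. It also gives $p_k(k)\ne0$.

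Finally let $p$ be finitely supported. For large $R$ the equation $p'=p-1_{l>R}(S-1)p'$ has a unique solution, and $p'\to p$ as $R\to\infty$. The support of $p'$ is bounded below, and $Sp'=0$ for $l>R$. Subtracting successively multiples of finitely many $p_k$ with $k\le R$, we reach a vector $p''$ supported in $\{l>R\}$ with $Sp''=0$ there. Then $p''=-1_{l>R}(S-1)p''$, so $p''=0$. Hence $p'$ lies in the span of the $p_k$.
\end{proof}

We call the components of $\{k\in\R:k^2\notin\Z\}$ \emph{bands}. Each band is parametrized by $E\in(0,1)$, with $dE=2|k|\,dk$. Let $O$ be the outer function with $|O|=|k|^{1/2}\langle k\rangle^{-3/2}/\omega$ on $\R$.

\begin{lemma}\label{hardy}
Let $\chi\in L^2$ be supported in $|x-x_0|\le R$, and let $F(k)=\Phi^*(\epsilon_k\chi)$. For every band $I$,
\begin{equation}\label{F}
\int_I\|F(k)\|^2|k|\,dk\le C_R\|\chi\|_{L^2}^2 .
\end{equation}
Moreover
\begin{equation}\label{H2}
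\Big\|O\beta\int\mu\chi\Big\|_{H^2}+\Big\|O\beta^*\int\mu^*\chi\Big\|_{H^2}\le C_R\|\chi\|_{L^2}.
\end{equation}
The constant $C_R$ is independent of $t$, $x_0$ and $I$.
\end{lemma}

\begin{proof}
On $I$ the integer $m=k^2-E$ is fixed, and $\epsilon_k\chi$ is a unimodular multiple of $\chi_k=e^{ik(x-x_0)-imy}\chi$. Fix $\kappa\in I$. Then
$$
\|F(k)\|\le\|\Phi^*\chi_\kappa\|+\int_I\|\Phi^*((x-x_0)\chi_s)\|\,ds,
$$
and \eqref{F} follows from \eqref{stone} and Minkowski's inequality. For \eqref{H2} we may assume $\chi$ real. Then
\begin{equation}\label{pq}
\int\mu(k)\chi=(p_k,F(k)),\qquad\overline{\int\mu^*(k)\chi}=(q_k,F(k)).
\end{equation}
Summing \eqref{F} over the bands with the weights $\langle m\rangle^{-3/2}$ gives \eqref{H2} with $L^2(\R)$ in place of $H^2$. By Lemma~\ref{smirnov} both functions are in $N^+$, so they are in $H^2$.
\end{proof}

\section{The limit of the Jost solutions}

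Let $t_j\to+\infty$ and $x_j/t_j\to c\in\R$, and suppose that $u(t_j,x+x_j,y)$ converges locally uniformly to $\phi$. By \eqref{ik}, $\phi\in Z$. Let $\mu_j,\mu_j^*$ be the corresponding translates of $\mu,\mu^*$. A superscript $\chi$ denotes integration against a compactly supported $\chi\in L^2$.

By \eqref{H2}, $\beta\mu_j$ and $\beta^*\mu^*_j$ are bounded in $L^2$ on all unit strips, locally uniformly in $k\in\C_+$. We apply Lemma~\ref{reg} and Montel's theorem. Along a subsequence, these functions and their $x$ derivatives converge locally uniformly in $(k,x,y)$. We call the limits $\beta\mu_\infty$ and $\beta^*\mu_\infty^*$. They solve the equations of Lemma~\ref{reg} with potential $\phi$ and obey its bounds. By \eqref{wr},
\begin{equation}\label{wrlim}
W(e_k\mu_\infty,e_k^{-1}\mu^*_\infty)=2ik .
\end{equation}
Also $O\beta\mu_j^\chi\to O\beta\mu_\infty^\chi$ weakly in $H^2$, and similarly for $\mu^*$.

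\subsection{The real axis}
For $k\in\Lambda_E$, the set $\Lambda^-_k=\{l\in\Lambda_E:\vartheta(k,l)<0\}$ is finite, by \eqref{phase}. Let $\tilde q_k$ be the component of $q_k$ orthogonal to all $q_l$, $l\in\Lambda_k^-$, and put
$$
\varpi(k)=\|\tilde q_k\|^2/|k| .
$$
This function depends only on $u_0$ and $c$. Since $(p_k,\tilde q_k)=|k|$, we have $|k|\omega^{-2}\le\varpi\le\omega^2/|k|$. Hence $\log\varpi\in L^1(dk/(1+k^2))$.

\begin{lemma}\label{real}
For real $\chi$ we have $\overline{\mu_\infty^{*\chi}}=\varpi\mu_\infty^\chi$ almost everywhere on $\R$, and
$$
\int_\R\varpi|\mu^\chi_\infty|^2\langle k\rangle^{-3}dk<\infty .
$$
\end{lemma}

\begin{proof}
Fix a band $I$. Let $F_j$ be the function of Lemma~\ref{hardy} for the time $t_j$ and the test function $\chi(x-x_j,y)$. By \eqref{F}, a subsequence converges weakly to some $F$ in the $L^2$ space of sections of $\mathfrak h_E$ over $I$. The limit satisfies \eqref{F}, and \eqref{pq} holds for $\mu_\infty$, $\mu^*_\infty$ and $F$.

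Let $l=l(k)\in\Lambda_E$ run through another band, and put $\theta_j(k)=kx_j+4k^3t_j$. By Lemma~\ref{bases},
\begin{equation}\label{osc}
(p_l,F_j(k))=e^{i(\theta_j(l)-\theta_j(k))}\sum_{m\ge0}\frac{(i(l-k))^m}{m!}\int\mu_j(l)\,x^me^{i(k^2-l^2)y}\chi ,
\end{equation}
where $k^2-l^2$ is a fixed integer. Let $g$ be smooth, with compact support in an open interval where $\vartheta>0$. One integration by parts gives, for large $j$,
$$
\Big|\int g(l)\,e^{i(\theta_j(l)-\theta_j(k)+sl)}dl\Big|\le\frac C{t_j+s},\qquad s\ge0 .
$$
By the Paley-Wiener theorem, $e^{i(\theta_j(l)-\theta_j(k))}f_j(l)$ therefore tends weakly to $0$ in $L^2$ of that interval whenever $f_j$ is bounded in $H^2$.

By \eqref{H2}, the $m$-th integral in \eqref{osc} is $(O\beta)^{-1}$ times a function of $H^2$ norm at most $C^{m+1}$. Testing on sets where $O^{-1}$ and $\omega$ are bounded, we get $(p_l,F)=0$ almost everywhere on $\{\vartheta>0\}$. For $(q_l,F_j)$, formula \eqref{osc} holds with $\overline{\mu_j^*}$ in place of $\mu_j$. So $(q_l,F)=0$ almost everywhere on $\{\vartheta<0\}$. On each such pair of bands, $\vartheta$ has finitely many zeros.

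Thus for almost every $k$, $F(k)$ is orthogonal to $p_l$ for all $l\notin\Lambda_k^-\cup\{k\}$. By Lemma~\ref{bases} it is a combination of the $q_l$, $l\in\Lambda_k^-\cup\{k\}$. It is also orthogonal to $q_l$ for $l\in\Lambda_k^-$, so $F(k)=\overline{f(k)}\,\tilde q_k$ for a scalar $f$. Then \eqref{pq} gives
$$
\mu_\infty^\chi=|k|f,\qquad\overline{\mu_\infty^{*\chi}}=\|\tilde q_k\|^2f,\qquad\varpi|\mu_\infty^\chi|^2=|k|\,\|F\|^2 .
$$
It remains to sum \eqref{F} over the bands.
\end{proof}

\subsection{The poles}
The next lemma replaces the norming constants of the classical theory. It needs no assumption on the length of the string or on the multiplicities. For a closed string $\lambda_0,\dots,\lambda_n$ and $k=\lambda_0+z$, consider the column vectors
$$
\Psi=\big(\psi(k_m)\big)_{0\le m\le n},\qquad\Psi^*=\big(\psi^*(k_m)/(2ik_m)\big)_{0\le m\le n}.
$$
Their components are meromorphic in $z$, with values in the space of functions $f$ on $\R\times(0,2\pi)$ such that $f,f_x=O(e^{N|x|})$, for a large fixed $N$.

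\begin{lemma}\label{lattice}
There is an invertible meromorphic matrix $C(z)$, independent of $t$, such that $C\Psi$ and $(C^T)^{-1}\Psi^*$ are holomorphic at $z=0$ for all $t$.
\end{lemma}

\begin{proof}
We use two facts: the kernel $\sum\Psi_m\otimes\Psi_m^*$ is holomorphic, by Lemma~\ref{strings}, and the matrix $W(\Psi,\Psi^*)$ is the identity, by \eqref{wr}.

Call $C$ \emph{admissible} at time $t$ if $C\Psi$ is holomorphic and its components are linearly independent at $z=0$. To find one, start with a large power of $z$ times the identity. As long as a combination of the components vanishes at $0$, replace one of the components involved by this combination divided by $z$. Each step lowers the order of $\det C$. This order is bounded below because $C=W(C\Psi,\Psi^*)$, so the process stops.

If $C$ is admissible, the first fact shows that $(C^T)^{-1}\Psi^*$ is holomorphic. The second shows that its components are independent at $0$. The matrices admissible at a given time differ exactly by invertible holomorphic left factors. So it suffices to show that a matrix admissible at $t_0$ remains admissible for nearby $t$.

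Replace $\Psi,\Psi^*$ by $C\Psi,(C^T)^{-1}\Psi^*$. Choose smooth test functions such that the matrices $M=(\int\Psi_m\chi_r)$ and $M'=(\int\Psi^*_m\chi'_r)$ are invertible at $(t,z)=(t_0,0)$. By the first fact, $M'^T\Psi$ and $M'^TM$ are holomorphic at $0$ for all $t$. By Cauchy's formula they are continuous in $t$. Hence $M^{-1}\Psi=(M'^TM)^{-1}M'^T\Psi$ is holomorphic in a fixed disc for $t$ near $t_0$. By Lemma~\ref{time}, so is
$$
M^{-1}\partial_tM=\Big(\int(M^{-1}\Psi)_m\,B^T\chi_r\Big).
$$
Solving this linear differential equation shows that $M$ stays holomorphic and invertible. Thus $\Psi=M(M^{-1}\Psi)$ is holomorphic, with independent components at $0$.
\end{proof}

We define $\Sigma_c$ to consist of the open strings, and of those points of closed strings at which $\im\theta$ takes the same value as at another point of the same string. We have
\begin{equation}\label{mono}
\frac d{ds}\im\theta\big(\sqrt{k^2+s}\big)\Big|_{s=0}=\Big(6-\frac c{2|k|^2}\Big)\im k .
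\end{equation}
So $\im\theta$ is strictly monotone along every closed string which avoids the disc $|k|^2\le1+|c|/12$. Hence $\Sigma_c$ is finite.

\begin{lemma}\label{poles}
There is a quotient $\Theta$ of two Blaschke products, depending only on $u_0$ and $c$ and with no zeros or poles in $\Sigma_c$, such that $\Theta\mu_\infty$ and $\Theta^{-1}\mu^*_\infty$ are holomorphic in $\C_+\setminus\Sigma_c$.
\end{lemma}

\begin{proof}
Take a closed string and reorder its indices so that $\im\theta(\lambda_m)$ is non-decreasing. By Gaussian elimination with pivots of least order, we may take the matrix $C$ of Lemma~\ref{lattice} upper triangular, with diagonal entries $z^{d_m}$. Then $(C^T)^{-1}$ is lower triangular with diagonal entries $z^{-d_m}$.

At time $t_j$ and after translation by $x_j$, the component $\Psi_m$ is $e^{i\theta_j(k_m)}$ times a function which converges on a small circle $|z|=\eta$. Let $\lambda_m\notin\Sigma_c$, and divide the $m$-th component of $C\Psi$ by $e^{i\theta_j(k_m)}$. The result is holomorphic in the disc. Its off-diagonal terms tend to $0$ on the circle, because they have strictly larger $\im\theta$. Hence $z^{d_m}\mu_\infty(k_m)$ is holomorphic at $0$. For $(C^T)^{-1}\Psi^*$ both the triangular form and the exponentials are reversed, so $z^{-d_m}\mu_\infty^*(k_m)$ is holomorphic too.

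By \eqref{wrlim} neither function vanishes at $0$. So $d_m$ is at most the order of $\beta$ at $\lambda_m$, and $-d_m$ is at most the order of $\beta^*$. The product over $\Sigma\setminus\Sigma_c$ of the Blaschke factors raised to the powers $d_m$ therefore converges, and we take it as $\Theta$.
\end{proof}

\section{Identification of the limit}

We keep the notation of Section~5. Let $\delta$ be the outer function with $|\delta|^2=\varpi$ on $\R$, and set
$$
m=\delta\Theta\mu_\infty,\qquad m^*=(\delta\Theta)^{-1}\mu_\infty^* .
$$
Let $n(\lambda)$ and $n^*(\lambda)$ be the orders of $\beta$ and $\beta^*$ at $\lambda$. Put
$$
P(k)=\prod_{\lambda\in\Sigma_c}(k-\lambda)^{n(\lambda)}(k-\bar\lambda)^{n^*(\lambda)},\qquad\bar P(k)=\overline{P(\bar k)},\qquad d=\deg P .
$$

\begin{lemma}\label{rigid}
After multiplying $m$ by a unimodular constant and $m^*$ by its inverse, we have
\begin{equation}\label{poly}
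Pm=\sum_{r=0}^da_r(x,y)k^r,\quad\bar Pm^*=\sum_{r=0}^d\overline{a_r}k^r,\quad a_d=1,\quad\phi=-2i\partial_xa_{d-1},
\end{equation}
where $a_{-1}=0$. The function $\phi$ is a multi-soliton with spectrum in $\Sigma_c$.
\end{lemma}

\begin{proof}
Let $\chi$ be real. The functions $Pm^\chi$ and $\bar Pm^{*\chi}$ are quotients of functions in $N^+$ by Blaschke products. They are holomorphic by Lemma~\ref{poles}, so they lie in $N^+$. By Lemma~\ref{real} they belong to $(k+i)^{d+2}H^2$, and their boundary values are complex conjugates. So the Fourier transform of $Pm^\chi$ is supported in $[0,\infty)$ and in $(-\infty,0]$. Thus $Pm^\chi$ is a polynomial of degree at most $d+1$.

This gives the two expansions, with coefficients $a_r$ which are linear combinations of finitely many $\mu_\infty(i\kappa)$, $\kappa>0$. In particular they satisfy the bounds of Lemma~\ref{reg}. Comparing leading terms in \eqref{wrlim} shows that the degree is $d$ and that $[|a_d|^2]=1$.

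Let $L_\phi$ and $L_0$ be the Lax operators with potentials $\phi$ and $0$. The equation for $m$ reads
$$
2i\partial_xa_{r-1}=-L_\phi a_r .
$$
So $a_d=a_d(y)$ and $2i\partial_xa_{d-1}=-ia_d'-\phi a_d$. Since $\partial_xa_{d-1}$ and $\phi$ vanish at infinity, $a_d$ is constant. This proves \eqref{poly}.

Next we show that $\phi$ is smooth. Suppose $\phi\in\cH^s$, $s\ge2$. Then $\phi\mu_\infty(i\kappa)\in\cH^s$. For $n\ge0$,
$$
\frac{|\xi|}{|n+\xi^2+2i\kappa\xi|}\le\frac C{1+|\xi|+n^{1/2}} .
$$
So the part of $\partial_x\mu_\infty(i\kappa)$ with modes $n\ge0$ is in $\cH^{s+1}$. By \eqref{poly} the same is true of $\phi$. As $\phi$ is real, $\phi\in\cH^{s+1}$. Hence $\phi$ and the $a_r$ are smooth and bounded, and all their derivatives vanish at infinity.

Let $\cP=\sum a_r(-i\partial_x)^r$. The ordinary differential operator $L_\phi\cP-\cP L_0$ annihilates all $e_k$, so it is zero. Taking formal adjoints shows that $\cP^*\cP=\sum b_r(-i\partial_x)^r$ commutes with $L_0$. This means that $2i\partial_xb_{r-1}=-L_0b_r$. Since the $b_r$ are bounded, descending induction shows that they are constant. Along a sequence $x\to\infty$ the $a_r$ tend to constants, and \eqref{wrlim} then gives
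$$
\cP^*\cP=(P\bar P)(-i\partial_x).
$$

Choose a basis $f_1,\dots,f_d$ of the solutions in $x$ of $\cP f=0$, smooth in $y\in\R$. Since $\cP L_0f_r=0$, each $L_0f_r$ is a combination of the basis with coefficients depending on $y$. Solving a linear equation in $y$, we may arrange that $L_0f_r=0$. As $(P\bar P)(-i\partial_x)f_r=0$, the $f_r$ have the form required in \eqref{multi}. Their Wronskian has no zeros, and $\partial_x\log\Wr=-ia_{d-1}$ by Abel's formula. With \eqref{poly} this gives \eqref{multi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
By \eqref{ik}, every sequence $u(t_j,x+x_j,y)$ has a locally uniformly convergent subsequence. If the limit is not zero, \eqref{far} lets us assume that $x_j/t_j\to c\in\R$, and Lemma~\ref{rigid} applies.

Suppose that $N\ge0$ profiles have been extracted, and let $\eta_N$ be the upper limit of the $L^\infty$ norm of the remainder. If $\eta_N=0$ we stop. Otherwise, along a subsequence, we choose $x_j^{N+1}$ where the remainder exceeds $\eta_N/2$. These points move away from the earlier ones, near which the remainder tends to $0$. They give a new profile with $\|\phi^{N+1}\|_{L^\infty}\ge\eta_N/2$. Since $\sum\|\phi^i\|_{L^2}^2\le\|u_0\|_{L^2}^2$, \eqref{sob} shows that $\eta_N\to0$. A diagonal argument gives the decomposition.

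If $\cZ\cap i(0,1]=\emptyset$, there are no open strings. By \eqref{mono}, $\Sigma_c$ is then empty for $c\le0$. For $c$ in a bounded set only finitely many strings can contribute, each for finitely many $c$. If $\cZ=\emptyset$, all profiles vanish.
\end{proof}

\begin{proof}[Proof of the asymptotics in Theorem~\ref{th2}]
For regular data each string is a pair $\{k,\lambda\}$ with $\lambda=\sigma k\in\cZ$. We have $\Sigma_c=\{k,\lambda\}$ if $c=c(\lambda)$, and $\Sigma_c=\emptyset$ if $c$ is not one of these velocities. By Theorem~\ref{th1} the velocities have no finite accumulation point.

The function $\cG$ has a simple pole at $\lambda$ and is holomorphic at $k$ and $\sigma\lambda$. Taking residues in \eqref{jump} at $k$ and at $\lambda$ gives
$$
\Res_k\psi\otimes\psi^*(k)=-\psi(\lambda)\otimes\Res_\lambda\psi^*\ne0 .
$$
Hence $\Res_k\psi=\gamma_0\psi(\lambda)$ and $\Res_\lambda\psi^*=-\gamma_0\psi^*(k)$ for some $\gamma_0\ne0$. By Lemma~\ref{time}, $\gamma_0$ is independent of $t$. With $c=c(\lambda)$ and $s=\lambda-k$, define
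$$
\gamma_\lambda=-\frac{\gamma_0}s\,\frac{(\delta\Theta)(k)}{(\delta\Theta)(\lambda)} .
$$
This number depends only on $u_0$ and $\lambda$.

Let $x_j/t_j\to c$. Along a subsequence, the function $\gamma_\lambda e_\lambda/e_k$ evaluated at $(t_j,x+x_j,y)$ either tends to infinity or converges to a multiple $\zeta$ of $e^{i(sx+y)}$. By \eqref{poly},
$$
m(z)=1+\frac r{z-k}+\frac{r'}{z-\bar\lambda},\qquad m^*(z)=\overline{m(\bar z)},\qquad\phi=-2i\partial_x(r+r').
$$
If the limit $\zeta$ is finite, the residue relations become
$$
r=-s\zeta\,m(\lambda),\qquad r'=\overline{s\zeta}\,m(\bar k).
$$
This linear system has determinant $\tau=|1+\zeta|^2+|s\zeta|^2/(4\im k\im\lambda)>0$, and Cramer's rule gives $r+r'=i\tau_x/\tau$. So $\phi=2\partial_x^2\log\tau$. If the limit is infinite, then $m(\lambda)=m(\bar k)=0$, so $r,r'$ are constant and $\phi=0$. In both cases $\phi$ is the limit of $Q_{\lambda,\gamma_\lambda}(t_j,x+x_j,y)$.

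Suppose that $R$ is not one of the velocities. We have shown that $u-\sum_{c(\lambda)\le R}Q_{\lambda,\gamma_\lambda}$ has only the local limit zero along sequences with $x_j\le Rt_j$. So it tends to $0$ uniformly on $x\le Rt$. On $x\ge Rt$ it is at most $CR^{-1/4}+o(1)$, by \eqref{far}.
\end{proof}

\section{Genericity of regular data}

In this section $t=0$ and $u$ denotes an element of $Y$. Let $\rho=e^{-\varepsilon|x|/10}$. By \eqref{sob} on strips, $u\mapsto\rho^{-2}u$ is bounded from $Y$ to $L^\infty$. Comparing traces of powers gives $\Delta=\det_3(1-\rho\tilde G\rho\cdot\rho^{-2}u)$. So $\Delta$ is analytic in $(k,u)$.

Compactly supported data are dense in $Y$: write $u=[u]+\partial_x^2f$, note that $e^{\varepsilon|x|}f$ and $e^{\varepsilon|x|}f_x$ are in $L^2$, and cut off $[u]$ and $f$. If $u$ is supported in $|x|\le R$, we shall perturb it by functions
\begin{equation}\label{h}
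h=\partial_x^2\chi,\qquad\chi\in C_0^\infty(\{x>R\}).
\end{equation}
A function which annihilates all such $h$ is affine in $x$ for $x>R$.

We need one unique continuation property. Let $L\psi=0$, with $e^{izy}\psi$ periodic for some $z\in\C$. \emph{If $\psi$ grows at most exponentially and vanishes for large $x$, then $\psi=0$.} Indeed, for $k^2\in z+\Z$ with $\im k$ large, $\nu=e_k^{-1}\psi$ is bounded and solves $\nu=Gu\nu$.

\begin{lemma}\label{inj}
Let $u$ be supported in $|x|\le R$ and let $\lambda\in\cZ$. Let $(\nu_i)$ and $(\nu^*_j)$ be linearly independent null functions of $1-\tilde G(\lambda)u$ and $1-\tilde G(\lambda)^Tu$. Then the matrices $M(h)=(\int h\nu_i\nu_j^*)$, with complex $h$ as in \eqref{h}, take all values.
\end{lemma}

\begin{proof}
Otherwise a nontrivial combination $\sum c_{ij}\nu_i\nu^*_j$ is affine in $x$ for $x>R$. It vanishes there because $\nu_j^*\to0$ at $+\infty$. Put $f_i=e_\lambda\nu_i$ and $f_i^*=e_\lambda^{-1}\sum_jc_{ij}\nu_j^*$. For $x>R$ we have $f_i=\sum_{n\ge0}\alpha_{in}e_{\sigma^n\lambda}$, which is analytic in $x$. The functions $K_m=\sum_i(\partial_x^mf_i)f_i^*$ tend to $0$ at $+\infty$, and the free equations give
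$$
i\partial_yK_m+\partial_x(2K_{m+1}-\partial_xK_m)=0 .
$$
Since $K_0=0$, all $K_m$ vanish. Hence $\sum_if_i(x',y)f_i^*(x,y)=0$ for $x,x'>R$. Letting $x'\to\infty$, we find successively that $\sum_i\alpha_{in}f_i^*=0$ for each $n$ and $x>R$. By unique continuation the sequences $(\alpha_{in})_n$ are independent. So $f_i^*=0$ for $x>R$, and unique continuation for $\overline{f_i^*}$ gives $c_{ij}=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th2}]
Let $K\subset\C_+$ be compact. By Hurwitz's theorem, the data whose zeros in $K$ satisfy the conditions of regularity form an open set. By Baire's theorem it suffices to show that this set meets every nonempty open $U\subset Y$.

Enlarge $K$ and shrink $U$ so that no zero lies on $\partial K$ and the total multiplicity in $K$ is constant. Then restrict to a neighborhood of a point where the number of distinct zeros is maximal. Now the zeros $\lambda_1(u),\dots,\lambda_N(u)$ in $K$ have constant multiplicities and are real analytic in $u$. Take $u\in U$ with compact support. A dot denotes the derivative in a direction \eqref{h}.

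\emph{Step 1: the zeros are simple.} Let $\lambda$ be one of them, of multiplicity $d$. Then $\Delta=(k-\lambda(u))^d$ times a nonvanishing function. So the first variation of $\log\Delta$ has polar part $-d\dot\lambda/(k-\lambda)$. By the formula for the derivative of a determinant, this is also minus the trace of $h$ times the polar part of $\tilde\Gamma$.

The leading Laurent coefficient of $\tilde\Gamma$ has the form $\sum_{i=1}^r\nu_i\otimes\nu_i^*$, with functions as in Lemma~\ref{inj}. Since $\tr M(h)$ does not vanish identically, the pole is simple and $d\dot\lambda=\tr M(h)$. The variation of $\tilde\Gamma$ is $\tilde\Gamma h\tilde\Gamma$. Comparing the double poles of the second variation of $\log\Delta$ therefore gives $d\dot\lambda^2=\tr M(h)^2$. Thus $d\tr M^2=(\tr M)^2$ for real $h$, hence for complex $h$, and hence for all $r\times r$ matrices $M$. This forces $d=r=1$, and
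$$
\dot\lambda=\int h\nu\nu^* .
$$
This functional is not zero, so after a small perturbation no $\lambda_j$ equals $i$.

\emph{Step 2: the leading coefficients of $\nu$ and $\nu^*$.} Let $l^2=\lambda^2+1$ and $\im l\ge0$. There are two choices of $l$ if $\lambda\in i(0,1)$, and one otherwise. From the kernel of $\tilde G$ we read off the behavior as $x\to+\infty$. The function $\nu$ tends to $\frac i{2\lambda}\int u\nu$. In $L^2_y$ we have $\nu^*=O(e^{-x\im(\lambda-l)})$, and the mode $e^{-iy}$ of $\nu^*$ decays strictly faster. The mode $e^{iy}$ is a combination of $e^{i(\lambda\mp l)x}$, in which the coefficient of $e^{i(\lambda-l)x}$ is $\frac1{2il}\int u\nu^*e_l/e_\lambda$. We claim that small perturbations \eqref{h} achieve
\begin{equation}\label{lead}
\int u\nu\ne0,\qquad\int u\nu^*e_l/e_\lambda\ne0 .
\end{equation}

Continue $l=\sqrt{k^2+1}$ to $k$ near $\lambda$, and set $\eta=(1+\tilde\Gamma u)(e_l/e_k)$. The second integral vanishes exactly when $\eta$ has no pole at $\lambda$. Suppose this is the case for $u+\tau h$, for each $h$ and all small $\tau$. Then $\dot\eta=\tilde\Gamma h\eta$ has no pole either, so $\int h\nu^*\eta(\lambda)=0$. Thus $\nu^*\eta(\lambda)$ is affine in $x$ for $x>R$. Now $\eta(\lambda)=e_l/e_\lambda+O(1)$, and the coefficient of $e^{i(\lambda-l)x+iy}$ in $\nu^*$ is zero. So each mode of $\nu^*\eta(\lambda)$ has mean value zero as $x\to+\infty$, and the product vanishes for $x>R$. Since $|\eta(\lambda)|\to\infty$, $\nu^*$ vanishes for large $x$. This contradicts unique continuation.

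For the first integral we argue in the same way with $\mu^*=1+\tilde\Gamma^Tu$ in place of $\eta$. We get that $\nu\mu^*(\lambda)$ is affine, with $\nu\to0$ and $\mu^*(\lambda)\to1$, which is again impossible. The conditions \eqref{lead} persist under further small perturbations. After finitely many steps they hold for all $\lambda_j$ and all admissible $l$.

\emph{Step 3: the zeros move independently.} We show that $u\mapsto(\lambda_1,\dots,\lambda_N)\in\C^N$ is a submersion at this $u$. If not, $\re\sum c_j\nu_j\nu_j^*=0$ for large $x$, with some $c_j\neq0$. Consider the mode $e^{iy}$ of this function. By Step~2, its most slowly decaying terms form a nontrivial combination of exponentials $e^{isx}$ with $s=\lambda_j-l$. These exponents are distinct, because $\lambda_j=(s-1/s)/2$. This is a contradiction.

So the image of $U$ contains an open subset of $\C^N$. The conditions $\lambda_j\in i(0,1]$, $\lambda_j=\sigma\lambda_{j'}$ and $c(\lambda_j)=c(\lambda_{j'})$, $j\neq j'$, define a nowhere dense set, since $c$ is real analytic and not constant. Hence some element of $U$ avoids all of them.
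\end{proof}

\begin{remark}
The remainders are bounded in $L^2$, so both theorems also hold in $L^p$, $2<p<\infty$. Negative times are covered by the symmetry $(t,x)\mapsto(-t,-x)$. The proof gives neither a rate nor a description of the radiation in $L^2$.
\end{remark}

\begin{remark}
For data which are not regular, we do not claim that the profiles in Theorem~\ref{th1} are independent of the sequence. Nor do we determine the velocities associated with the finitely many points of $\cZ\cap i(0,1]$.
\end{remark}

\begin{remark}
In the proof of Theorem~\ref{th1}, exponential decay is used only in Step~3 of Lemma~\ref{smirnov}. The other arguments need only $u_0\in Z$ and $xu_0\in L^2$. The case of general data in the energy space is left open.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BC} R. Beals, R. Coifman, \emph{Scattering and inverse scattering for first order systems}, Comm. Pure Appl. Math. 37 (1984).
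\bibitem{DZ} P. Deift, X. Zhou, \emph{A steepest descent method for oscillatory Riemann-Hilbert problems}, Ann. of Math. 137 (1993).
\bibitem{DLP} S. Donmazov, J. Liu, P. Perry, \emph{Large-time asymptotics for the Kadomtsev-Petviashvili I equation}, arXiv:2409.14480.
\bibitem{FA} A. Fokas, M. Ablowitz, \emph{On the inverse scattering of the time-dependent Schr\"odinger equation and the associated Kadomtsev-Petviashvili (I) equation}, Stud. Appl. Math. 69 (1983).
\bibitem{Ga} J. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.
\bibitem{GGM} L. Gassot, P. G\'erard, P. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin-Ono equation}, arXiv:2601.10488.
\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim, D. Tataru, \emph{The lifespan of small data solutions to the KP-I}, Int. Math. Res. Not. (2017).
\bibitem{IK} A. Ionescu, C. Kenig, \emph{Local and global well-posedness of periodic KP-I equations}, in Mathematical aspects of nonlinear dispersive equations, Ann. of Math. Stud. 163, 2007.
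\bibitem{IKT} A. Ionescu, C. Kenig, D. Tataru, \emph{Global well-posedness of the KP-I initial-value problem in the energy space}, Invent. Math. 173 (2008).
\bibitem{KT} H. Koch, N. Tzvetkov, \emph{On finite energy solutions of the KP-I equation}, Math. Z. 258 (2008).
\bibitem{LGZZ} C. Lester, A. Gelash, D. Zakharov, V. Zakharov, \emph{Lump chains in the KP-I equation}, arXiv:2102.07038.
\bibitem{Ma} S. Manakov, \emph{The inverse scattering transform for the time-dependent Schr\"odinger equation and Kadomtsev-Petviashvili equation}, Physica D 3 (1981).
\bibitem{MMPP} A. Mendez, C. Mu\~noz, F. Poblete, J. Pozo, \emph{Long time asymptotics of large data in the Kadomtsev-Petviashvili models}, arXiv:2101.08921.
\bibitem{PS} D. Pelinovsky, Yu. Stepanyants, \emph{Self-focusing instability of plane solitons and chains of two-dimensional solitons in positive-dispersion media}, JETP 77 (1993).
\bibitem{Re} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011).
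\bibitem{Ro} T. Robert, \emph{Global well-posedness of partially periodic KP-I equation in the energy space and application}, arXiv:1706.06903.
\bibitem{RT1} F. Rousset, N. Tzvetkov, \emph{Transverse nonlinear instability for two-dimensional dispersive models}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{RT2} F. Rousset, N. Tzvetkov, \emph{Stability and instability of the KdV solitary wave under the KP-I flow}, Comm. Math. Phys. 313 (2012).
\bibitem{SW} G. Segal, G. Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985).
\bibitem{Si} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.
\bibitem{Ya} D. Yafaev, \emph{Mathematical scattering theory: general theory}, Amer. Math. Soc., 1992.
\bibitem{Za} A. Zaitsev, \emph{Formation of stationary waves by superposition of solitons}, Sov. Phys. Dokl. 28 (1983).
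\bibitem{Zh} X. Zhou, \emph{Inverse scattering transform for the time dependent Schr\"odinger equation with applications to the KPI equation}, Comm. Math. Phys. 128 (1990).
\end{thebibliography}
\end{document}
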